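\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CF}{\mathcal F}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{top}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Equilibrium states and homoclinic classes in dimension 3]
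{Finiteness of equilibrium states for smooth flows in dimension 3 and a sharp threshold for their spectral decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for any $C^\infty$ flow on a closed 3-manifold, singularities allowed, any H\"older continuous potential has only finitely many ergodic equilibrium states with entropy above a given positive number. This comes from an inequality: a limit of measures taken from distinct homoclinic classes has at least twice their limiting entropy. We show that the factor two is optimal. Every closed 3-manifold carries a $C^\infty$ flow without singularity which has infinitely many homoclinic classes of entropy almost $\htop/2$. Thus the spectral decomposition theorem of Buzzi, Crovisier and Sarig for surface diffeomorphisms does not extend to flows. We prove that it does extend if homoclinic classes are replaced by chain recurrence classes.
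\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}
The subject of this paper is the number of equilibrium states of a smooth flow in dimension 3. For Axiom A flows the answer has been known since the work of Sinai, Ruelle and Bowen. For Lorenz-like flows, Leplaideur \cite{Lep} obtained that a singular hyperbolic attractor has at most one regular equilibrium state for any H\"older continuous potential $V$. Along the ray $\beta V$, this state persists up to a critical value of $\beta$, possibly infinite, after which the singularities take over. Pacifico, Yang and Yang have treated open and dense sets of sectional hyperbolic attractors \cite{PYY1} and of star flows \cite{PYY2}. We ask what remains of this picture when no hyperbolicity at all is assumed.

The model is the theory of $C^\infty$ surface diffeomorphisms due to Buzzi, Crovisier and Sarig \cite{BCS1}. It has two parts.
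\begin{itemize}
\item \emph{Local uniqueness.} A homoclinic class of measures contains at most one equilibrium state for a given H\"older continuous potential.
\item \emph{Spectral decomposition.} For every $a>0$, only finitely many homoclinic classes have entropy larger than $a$.
\end{itemize}
Together they give finiteness of the ergodic equilibrium states with entropy larger than $a$, whatever the potential.

Local uniqueness is now known for flows. It was proved by Buzzi, Crovisier and Lima \cite{BCL} in the absence of singularities, and by Li and Liu \cite{LL} and Buzzi, Crovisier, Lima, Luo and Yang \cite{BCLLY} in general. The proof of the spectral decomposition relies on the topology of the plane, and for flows only its high entropy end has been reached. Zang \cite{Zang} proved that a $C^\infty$ flow in dimension 3 with positive entropy and no singularity has finitely many ergodic measures of maximal entropy, and singularities were allowed in \cite{LL,BCLLY}. Burguet, Luo and Yang \cite[Theorem F]{BLY} obtained the spectral decomposition for $a>\htop/2$, for flows without singularity. As far as we know, the most general result on equilibrium states is \cite[Theorem D]{LL}, which gives finiteness when $\max V-\min V<\htop$.

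Here we remove every smallness condition on the potential. We also settle the question of the spectral decomposition: it is false for flows, and $\htop/2$ is the exact threshold. Infinitely many classes with entropy bounded below were known for $C^1$ diffeomorphisms \cite{BCF}, where they reflect the lack of smoothness. Our example is $C^\infty$.

\subsection{Settings and statement of results}
Throughout, $M$ is a closed 3-dimensional manifold, $X$ is a $C^\infty$ vector field on $M$ and $f_t$ is its flow. Nothing is assumed on the set of singularities of $X$. The words \emph{invariant} and \emph{ergodic} refer to the flow. We write $h(\mu)$ for the entropy of an invariant probability measure $\mu$ under $f_1$, and $\htop(X)$ for the topological entropy of $f_1$.

\begin{definition}
The pressure of a continuous function $V:M\to\R$ is
$$\CP(V)=\sup_\mu\Big\{h(\mu)+\int V\,d\mu\Big\},$$
where $\mu$ runs over the invariant probability measures. A measure which realizes the supremum is an equilibrium state for $V$.
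\end{definition}

Equilibrium states exist because $X$ is $C^\infty$ \cite{New}, and their ergodic components are again equilibrium states. An ergodic measure is \emph{regular} if it is not carried by a singularity. It is \emph{hyperbolic} if it is regular and has one positive and one negative Lyapunov exponent; the third one, along the flow, is zero. By Ruelle's inequality, every ergodic measure with positive entropy is hyperbolic.

We set $m(V)=\max_\mu\int V\,d\mu$ and call \emph{$V$-maximizing} the measures which realize this maximum. We also set
$$\beta_c=\sup\{\beta\ge0:\ \CP(\beta V)>\beta\, m(V)\}\in[0,+\infty],\qquad \sup\emptyset=0.$$

\begin{theoremalph}\label{th-A}
Let $X$ be a $C^\infty$ vector field on a closed 3-manifold and let $V$ be H\"older continuous. For every $a>0$, $V$ has only finitely many ergodic equilibrium states with entropy at least $a$. Moreover:
\begin{enumerate}
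\item For $0\le\beta<\beta_c$, the potential $\beta V$ has finitely many ergodic equilibrium states, all regular and with positive entropy. Their number is bounded on compact subsets of $[0,\beta_c)$.
\item For $\beta>\beta_c$, every equilibrium state for $\beta V$ has zero entropy and is $V$-maximizing.
\end{enumerate}
\end{theoremalph}

The condition of \cite{LL} covers the range $\beta<\htop(X)/(\max V-\min V)$, and $\beta_c$ is at least this number. In contrast with \cite{Lep}, we claim neither uniqueness nor analyticity of the pressure.

Two hyperbolic measures are \emph{homoclinically related} if the weak unstable manifolds of typical points of each one meet transversally the weak stable manifolds of typical points of the other (see Definition \ref{def-order}). The equivalence classes are the \emph{homoclinic classes}. The entropy of a class is the supremum of the entropies of its members. Theorem \ref{th-A} comes from the following inequality.

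\begin{theoremalph}\label{th-B}
Let $(\nu_n)$ be hyperbolic measures which belong to pairwise distinct homoclinic classes. If $\nu_n\to\mu$ in the weak* topology, then
$$\limsup_{n\to+\infty}h(\nu_n)\le\frac12\,h(\mu).$$
\end{theoremalph}

We recall that two chain recurrent points are in the same \emph{chain recurrence class} if each can be joined to the other by pseudo-orbits with arbitrarily small jumps.

\begin{theoremalph}\label{th-C}
Let $X$ be a $C^\infty$ vector field on a closed 3-manifold.
\begin{enumerate}
\item For every $a>0$, only finitely many chain recurrence classes have topological entropy larger than $a$.
\item For every $a>\frac12\htop(X)$, only finitely many homoclinic classes have entropy larger than $a$.
\end{enumerate}
\end{theoremalph}

Item (2) is due to \cite{BLY} when $X$ has no singularity. For surface diffeomorphisms, the $\limsup$ in Theorem \ref{th-B} is always zero \cite[Theorem 5.2]{BCS1}, so one could expect the constant $\frac12$ to be an artifact of the proofs. It is not.

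\begin{theoremalph}\label{th-D}
Let $M$ be any closed 3-manifold and $\eps>0$. There exist a $C^\infty$ vector field $X$ on $M$, without singularity and with $\htop(X)>0$, and an infinite sequence of disjoint suspended horseshoes $\widehat\Lambda_k$, such that
\begin{enumerate}
\item $\htop(X|\widehat\Lambda_k)>(\frac12-\eps)\htop(X)$ for every $k$,
\item $W^u(\widehat\Lambda_k)\cap W^s(\widehat\Lambda_{k'})=\emptyset$ whenever $k\ne k'$.
\end{enumerate}
In particular, $X$ has infinitely many homoclinic classes with entropy larger than $(\frac12-\eps)\htop(X)$, and the constant $\frac12$ is optimal in Theorems \ref{th-B} and \ref{th-C}.
\end{theoremalph}

\subsection{Plan of the paper and main ingredients of the proof}
Section \ref{sec-classes} collects what we need from Pesin theory. Local uniqueness is quoted there. It is used only for Theorem \ref{th-A}.

Section \ref{sec-loss} contains the main estimate. Suppose that the unstable curves of the $\nu_n$ never cross the stable manifolds of some part $\mu'$ of the limit $\mu$. Near $\mu'$ they must then be almost tangent to these manifolds. They are not stretched there, and so the entropy of $\mu'$ is lost for the $\nu_n$. The tool is Yomdin's reparametrization of curves \cite{Yom}, with a cost controlled by the derivative along the curve as in Burguet's work \cite{Bur20}. The idea of bounding $\limsup h(\nu_n)$ by the entropy of a part of $\mu$ comes from \cite{BCS2,Bur24}, and it is also behind \cite{Zang,BLY}. In those papers the part is defined through the expansion along the orbits of the $\nu_n$. Here it is defined by the homoclinic relation itself. As a result we need no uniform control of the Pesin blocks of the $\nu_n$, and singularities need no special treatment. Each homoclinic class charged by $\mu$ is lost either for the flow or for the reversed flow, which gives the factor $\frac12$.

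Section \ref{sec-example} constructs the example. We start from an explicit piecewise affine map, which moves digits between its two coordinates in the manner of Moore's generalized shifts \cite{Moore}. An orbit reads a word of length $k$ near a horseshoe, reads the same word backwards near a mirror image of this horseshoe, and then spends $k$ steps near a saddle. The word is read twice but chosen only once, which is why half of the entropy is reached. The integer $k$ is conserved, because an orbit that would change it leaves the domain of the map. On a surface such an orbit could come back. In a 3-manifold we trap it with Wilson's plugs \cite{Wil}.

The theorems are proved in Section \ref{sec-end}.

\section{Homoclinic classes of measures}\label{sec-classes}

\subsection{Pesin blocks}
Let $x$ be typical for a hyperbolic measure. Its strong stable and strong unstable manifolds $W^{ss}(x)$ and $W^{uu}(x)$ are immersed $C^\infty$ curves. Their saturations by the flow are the immersed surfaces $W^{cs}(x)$ and $W^{cu}(x)$. We say that a $C^1$ curve \emph{crosses} a surface if they meet transversally at a point which is interior to both. Crossing persists under $C^1$-small perturbations of the curve and of the surface.

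We use the following standard facts of Pesin theory for the map $f_1$ (see \cite{BP}, and \cite[Section 2]{BCS1}, \cite[Section 10]{BCL} for the inclination lemma). There is an increasing sequence of compact sets $K_\ell$, containing no singularity, whose union has full measure for every hyperbolic measure, with the following properties.

\begin{enumerate}
\item[(P1)] On $K_\ell$ there is a continuous splitting $E^{ss}\oplus\R X\oplus E^{uu}$. Each $x\in K_\ell$ has local strong manifolds $W^{ss}_\ell(x)$ and $W^{uu}_\ell(x)$. They are open $C^\infty$ arcs, tangent at $x$ to $E^{ss}$ and $E^{uu}$, and they depend continuously on $x\in K_\ell$ in the $C^1$ topology. The same holds for the open disc $W^{cs}_\ell(x)$ obtained by flowing $W^{ss}_\ell(x)$ for a small fixed time in both directions. It is tangent at $x$ to $E^{cs}=E^{ss}\oplus\R X$.
\item[(P2)] There is $B_\ell\ge1$ such that $\|Df_t|_{E^{cs}(x)}\|<B_\ell$ for all $x\in K_\ell$ and $t\ge0$.
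\item[(P3)] (Inclination lemma.) Let $y\in K_\ell$ be a limit of points $f_{n_j}(y)\in K_\ell$, for some integers $n_j\to+\infty$. If a curve $\gamma$ crosses $W^{cs}(y)$, then every compact arc of $W^{uu}_\ell(y)$ is a $C^1$ limit of arcs contained in $\bigcup_tf_t(\gamma)$.
\end{enumerate}

Property (P2) holds because $E^{ss}$ is contracted and $Df_t(X(x))=X(f_t(x))$ is bounded, while $\|X\|$ and the angle between $X$ and $E^{ss}$ are bounded below on $K_\ell$.

\subsection{The homoclinic order}
The next definition is the one of \cite{BCS1,BCL}.

\begin{definition}\label{def-order}
For hyperbolic measures $\nu$ and $\nu'$, we write $\nu\preceq\nu'$ if there are sets $G$ and $G'$ with $\nu(G)>0$ and $\nu'(G')>0$, such that $W^{cu}(x)$ and $W^{cs}(y)$ have a point of transverse intersection for all $x\in G$ and $y\in G'$. The measures are homoclinically related if $\nu\preceq\nu'$ and $\nu'\preceq\nu$.
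\end{definition}

The weak manifolds depend only on the orbit. By ergodicity, $G$ and $G'$ can thus be taken invariant and of full measure. Replacing $X$ by $-X$ reverses the relation $\preceq$. The following lemma is well known, and we recall its proof to make clear that singularities play no role.

\begin{lemma}\label{lem-order}
The relation $\preceq$ is reflexive and transitive. There are at most countably many homoclinic classes, and each is a Borel set of measures.
\end{lemma}

\begin{proof}
By (P1), each $K_\ell$ is covered by finitely many relatively open sets $O$ such that $W^{uu}_\ell(x)$ crosses $W^{cs}_\ell(y)$ for all $x,y\in O$. Every hyperbolic measure charges one of these countably many sets, and two measures which charge the same set are homoclinically related. This gives reflexivity and, once transitivity is known, the last assertion.

Assume $\nu\preceq\nu'\preceq\nu''$, with invariant sets of full measure in the definition. Take $y$ in the two sets attached to $\nu'$. By Poincar\'e recurrence we may assume that, for some $\ell$, infinitely many backward iterates of $y$ under $f_1$ lie in $K_\ell$, and that all of them satisfy the hypothesis of (P3). Let $x$ and $z$ be in the sets attached to $\nu$ and $\nu''$. The curve $W^{uu}(y)$ crosses $W^{cs}(z)$. Hence so does $W^{uu}_\ell(y')$, for some backward iterate $y'\in K_\ell$ of $y$. On the other hand, $W^{cu}(x)$ contains a curve which crosses $W^{cs}(y)=W^{cs}(y')$. By (P3), $W^{cu}(x)$ contains a curve which crosses $W^{cs}(z)$. Thus $\nu\preceq\nu''$.
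\end{proof}

\subsection{Two results from the literature}

\begin{theorem}[{\cite[Theorem B]{LL}, \cite[Corollary 1.6]{BCLLY}; \cite{BCL} without singularities}]\label{th-locuniq}
If $V$ is H\"older continuous, each homoclinic class contains at most one equilibrium state for $V$.
\end{theorem}

Let $g$ be a $C^2$ diffeomorphism of $M$ and let $\nu$ be a $g$-ergodic measure with a positive Lyapunov exponent. Denote by $d^u$ the distance along the unstable manifolds $W^{uu}$, and set
$$W(y,m,\rho)=\{y'\in W^{uu}(y):\ d^u(g^jy,g^jy')<\rho\text{ for }0\le j<m\}.$$

\begin{theorem}[{Ledrappier--Young \cite[Section 7.2]{LY}}]\label{th-LY}
There is a measurable partition $\xi$ subordinate to the unstable manifolds, with conditional measures $\nu_y$, such that for $\nu$-almost every $y$,
$$\lim_{\rho\to0}\ \liminf_{m\to+\infty}-\frac1m\log\nu_y\big(W(y,m,\rho)\big)=h_\nu(g).$$
\end{theorem}

\section{Loss of entropy without crossing}\label{sec-loss}

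We extend entropy to finite invariant measures by $h(c\mu)=c\,h(\mu)$ for $c\ge0$, and we do the same for the entropy relative to a partition. Both are then additive in the measure. This section is devoted to the next proposition.

\begin{proposition}\label{prop-loss}
Let $(\nu_n)$ be hyperbolic measures which converge to $\mu=\mu'+\mu''$, where $\mu'$ and $\mu''$ are invariant and mutually singular. Assume that almost every ergodic component $\eta$ of $\mu'$ is hyperbolic and satisfies $\nu_n\not\preceq\eta$ for all $n$. Then
$$\limsup_{n\to+\infty}h(\nu_n)\le h(\mu'').$$
\end{proposition}

We embed $M$ in some $\R^N$ and use the induced metric. We fix $\lambda>0$ such that $\|Df_t\|\le e^{\lambda|t|}$ for all $t$, and an integer $r\ge2$.

\subsection{Small curves}

\begin{definition}
A $C^r$ map $\gamma:[-2,2]\to\R^N$ is $\eps$-small if $|\gamma^{(i)}(t)|\le\eps$ for all $t$ and all $1\le i\le r$. A reparametrization is an affine map $\theta:\R\to\R$, possibly constant, such that $\theta([-1,1])\subset[-1,1]$. A family of reparametrizations covers $E\subset[-1,1]$ if the intervals $\theta([-1,1])$ do.
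\end{definition}

A reparametrization maps $[-2,2]$ into itself and has slope at most 1 in absolute value. Hence $\gamma\circ\theta$ is $\eps$-small whenever $\gamma$ is. The next lemma is an elementary form of the lemmas of \cite{Yom,Bur20}.

\begin{lemma}\label{lem-yomdin}
There is $C\ge1$, depending only on $r$ and $N$, with the following property. Let $A,B\ge1$, let $\Gamma$ be $A$-small and let $E\subset[-1,1]$. Then $E$ is covered by reparametrizations $\theta$ such that $\Gamma\circ\theta$ is $1$-small, and whose number is at most
\begin{enumerate}
\item $2A$ in all cases,
\item $CBA^{1/(r-1)}$ if $\diam\Gamma(E)\le1$, or if $|\Gamma'|\le B$ on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cut $[-1,1]$ into $\lceil A\rceil$ equal intervals.

For (2), set $l=A^{-1/(r-1)}\le1$ and cut $[-1,1]$ into at most $3/l$ intervals of length at most $l$. Let $J$ be one of them, $t_0$ its center, and $P$ the Taylor polynomial of $\Gamma$ of order $r-1$ at $t_0$. For $|t-t_0|\le l$ and $0\le i\le r$,
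\begin{equation}\label{eq-taylor}
|(\Gamma-P)^{(i)}(t)|\le Al^{r-i}=l^{1-i}.
\end{equation}
Therefore $E\cap J$ is contained in $\{t\in J:|P(t)-c|\le2\}$ for some $c\in\R^N$ in the first case, and in $\{t\in J:|P'(t)|\le2B\}$ in the second case. Each of these sets is defined by a polynomial inequality of degree at most $2r-2$, so it is a union of at most $2r$ closed intervals.

Let $\theta_0$ map $[-1,1]$ affinely onto one of these intervals. Its slope is at most $l/2$, and $\theta_0([-2,2])\subset[t_0-l,t_0+l]$. By \eqref{eq-taylor}, $(\Gamma-P)\circ\theta_0$ is $1$-small. On $[-1,1]$ we have $|P\circ\theta_0-c|\le2$ or $|(P\circ\theta_0)'|\le2B$. All norms on the polynomials of degree less than $r$ are equivalent, so $P\circ\theta_0$ is $C_0B$-small for a constant $C_0$ depending on $r$ and $N$. It remains to apply (1) to $\Gamma\circ\theta_0$, which is $(C_0B+1)$-small.
\end{proof}

\subsection{Curves near a Pesin block}
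We now assume the hypotheses of Proposition \ref{prop-loss}. Fix $\delta>0$ and choose $\ell$ such that $\mu'(M\setminus K_\ell)<\delta$. Let $K$ be the support of the restriction of $\mu'$ to $K_\ell$, and set $B=B_\ell$. Then $K$ is compact and $\mu'(M\setminus K)<\delta$. We call a curve \emph{non-crossing} if it crosses none of the discs $W^{cs}_\ell(z)$, $z\in K$.

\begin{lemma}\label{lem-noncross}
For every $n$ and $\nu_n$-almost every $x$, there is $\ell'$ such that $x\in K_{\ell'}$ and all the curves $f_t(W^{uu}_{\ell'}(x))$, $t\in\R$, are non-crossing.
\end{lemma}

\begin{proof}
Almost every $x$ lies in the support of the restriction of $\nu_n$ to some $K_{\ell'}$. Suppose that $f_t(W^{uu}_{\ell'}(x))$ crosses $W^{cs}_\ell(z)$ with $z\in K$. By (P1), the same holds for all $x'$ in a neighborhood $G$ of $x$ in $K_{\ell'}$ and all $z'$ in a neighborhood $G'$ of $z$ in $K_\ell$. We have $\nu_n(G)>0$ and $\mu'(G')>0$. Hence $\nu_n\preceq\eta$ for a set of ergodic components $\eta$ of $\mu'$ of positive measure, contrary to the hypothesis.
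\end{proof}

An ergodic flow has an ergodic time-$L$ map for all but countably many $L$ \cite{PS}. We can therefore take $L$, as large as we wish, such that every $\nu_n$ is ergodic for $g:=f_L$. Set $A=2e^{\lambda L}$.

\begin{lemma}\label{lem-step}
There are $\eps>0$ and a neighborhood $U$ of $K$, with $\mu(\partial U)=0$, such that for every $\eps$-small curve $\gamma$ in $M$:
\begin{enumerate}
\item $g\circ\gamma$ is $A\eps$-small,
\item if $\gamma$ is non-crossing, $t\in[-1,1]$ and $\gamma(t)\in U$, then $|(g\circ\gamma)'(t)|\le B\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $g$ to a neighborhood of $M$ in $\R^N$ by composing it with the nearest point projection. At points of $M$, the derivative of the extension has norm at most $e^{\lambda L}$. For $1\le i\le r$, the chain rule writes $(g\circ\gamma)^{(i)}$ as $Dg\cdot\gamma^{(i)}$ plus terms which each contain at least two derivatives of $\gamma$. Its norm is thus at most $e^{\lambda L}\eps+O(\eps^2)$, and (1) holds for a small $\eps$, which we fix.

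Suppose that (2) fails for every neighborhood of $K$. Then there are non-crossing $\eps$-small curves $\gamma_j$ and $t_j\in[-1,1]$, such that $\gamma_j(t_j)$ tends to some $z\in K$ and $|(g\circ\gamma_j)'(t_j)|>B\eps$. Since $r\ge2$, we may assume that $t_j\to t$ and that $\gamma_j\to\gamma$ in the $C^1$ topology on $[-2,2]$. Then
$$\gamma(t)=z,\qquad|\gamma'(t)|\le\eps,\qquad|Dg(z)\gamma'(t)|\ge B\eps.$$
By (P2), $\gamma'(t)\notin E^{cs}(z)$. So $\gamma$ crosses $W^{cs}_\ell(z)$, and so does $\gamma_j$ for large $j$. This is a contradiction. Hence (2) holds on the $\rho$-neighborhood of $K$ for all small $\rho$, and all but countably many of these neighborhoods have a $\mu$-negligible boundary.
\end{proof}

\subsection{A partition which ignores $\mu'$}
Let $\CF$ be a finite partition of $M$ into sets of diameter at most $\eps$ with $\mu$-negligible boundaries. Since $\mu'$ and $\mu''$ are mutually singular, there is a compact set $K''$ with $\mu'(K'')=0$ and $\mu''(M\setminus K'')<\delta$. Take a neighborhood $U''$ of $K''$ such that
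$$\mu(\partial U'')=0\quad\text{and}\quad\mu'(U'')\log\#\CF\le1.$$
Let $\CQ$ be the partition of $M$ whose elements are
$$U''\cap g^{-1}(F)\ \ (F\in\CF),\qquad U\setminus U'',\qquad Q_*:=M\setminus(U\cup U'').$$
They have $\mu$-negligible boundaries, and $\mu(Q_*)<2\delta$. The partition $\CQ$ is obtained from a partition into three sets by cutting one of them, $U''$, into at most $\#\CF$ pieces. Hence $h_{\mu'}(g,\CQ)\le\log3+\mu'(U'')\log\#\CF$, and
\begin{equation}\label{eq-hQ}
h_\mu(g,\CQ)=h_{\mu'}(g,\CQ)+h_{\mu''}(g,\CQ)\le\log3+1+L\,h(\mu'').
\end{equation}

We set $c(Q_*)=2A$, and $c(Q)=CBA^{1/(r-1)}$ for the other elements $Q$ of $\CQ$. We also regard $c$ as a function on $M$, constant on the elements of $\CQ$.

\begin{lemma}\label{lem-count}
For every $n$,
$$h_{\nu_n}(g)\le h_{\nu_n}(g,\CQ)+\int\log c\,d\nu_n.$$
\end{lemma}

\begin{proof}
Write $\nu=\nu_n$ and fix $\kappa>0$. Let $\CQ^m(y)$ be the element of $\bigvee_{j<m}g^{-j}\CQ$ which contains $y$. By Theorem \ref{th-LY} and the theorems of Shannon--McMillan--Breiman and Birkhoff, there are $\rho>0$, $m_0$ and a set $E$ with $\nu(E)>0$, such that for $y\in E$ and $m\ge m_0$,
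\begin{align}
\nu_y(W(y,m,\rho))&\le e^{-m(h_\nu(g)-\kappa)},\label{eq-E1}\\
\nu(\CQ^m(y))&\ge e^{-m(h_\nu(g,\CQ)+\kappa)},\label{eq-E2}\\
\prod_{j<m}c(g^jy)&\le e^{m(\int\log c\,d\nu+\kappa)}.\label{eq-E3}
\end{align}
For almost every $x\in E$, each neighborhood of $x$ in $W^{uu}(x)$ meets $E$ in a set of positive $\nu_x$-measure. Take such an $x$ which also satisfies Lemma \ref{lem-noncross}. Let $\gamma_0$ be an $\eps$-small parametrization of an arc of $W^{uu}_{\ell'}(x)$ centered at $x$. Then
$$E_0:=E\cap\xi(x)\cap\gamma_0([-1,1])$$
has positive $\nu_x$-measure, and all the curves $g^j\circ\gamma_0\circ\theta$ are non-crossing.

\smallskip
$\bullet$ We claim that for any $Q_0,\dots,Q_{m-1}$ in $\CQ$, the set
$$\{t\in[-1,1]:\ g^j(\gamma_0(t))\in Q_j\text{ for }0\le j<m\}$$
is covered by at most $\prod_{j<m}c(Q_j)$ reparametrizations $\theta$ such that $g^j\circ\gamma_0\circ\theta$ is $\eps$-small for all $0\le j\le m$.

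This is clear for $m=0$. Let $\theta$ be one of the reparametrizations at stage $m$, and let $Q_m\in\CQ$. Set
$$\gamma=g^m\circ\gamma_0\circ\theta,\qquad\Gamma=\eps^{-1}\,g\circ\gamma,\qquad E'=\{t\in[-1,1]:\gamma(t)\in Q_m\}.$$
By Lemma \ref{lem-step}, $\Gamma$ is $A$-small. If $Q_m=U''\cap g^{-1}(F)$, then $\diam\Gamma(E')\le1$. If $Q_m=U\setminus U''$, then $|\Gamma'|\le B$ on $E'$, again by Lemma \ref{lem-step}. In these two cases, and also if $Q_m=Q_*$, Lemma \ref{lem-yomdin} covers $E'$ by at most $c(Q_m)$ reparametrizations $\theta'$ such that $g\circ\gamma\circ\theta'$ is $\eps$-small. The maps $\theta\circ\theta'$ prove the claim at stage $m+1$.

\smallskip
$\bullet$ Let $m\ge m_0$. By \eqref{eq-E2}, the points of $E_0$ have at most $e^{m(h_\nu(g,\CQ)+\kappa)}$ itineraries of length $m$. For each of them the claim provides a family of arcs, whose number is bounded by \eqref{eq-E3}. Cut each arc into at most $2\eps/\rho+1$ subarcs whose first $m$ iterates have length less than $\rho$. A subarc which contains a point $y\in E_0$ is contained in $W(y,m,\rho)$, and $\nu_y=\nu_x$. By \eqref{eq-E1},
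$$0<\nu_x(E_0)\le\Big(\frac{2\eps}\rho+1\Big)\exp\Big[m\Big(h_\nu(g,\CQ)+\int\log c\,d\nu-h_\nu(g)+3\kappa\Big)\Big].$$
We conclude by letting $m\to+\infty$ and then $\kappa\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-loss}}
The elements of $\CQ$ have $\mu$-negligible boundaries. Hence $\nu_n(Q_*)\to\mu(Q_*)<2\delta$ and $\limsup_nh_{\nu_n}(g,\CQ)\le h_\mu(g,\CQ)$. Since $h_{\nu_n}(g)=L\,h(\nu_n)$, Lemma \ref{lem-count} and \eqref{eq-hQ} give
$$L\limsup_{n\to+\infty}h(\nu_n)\le L\,h(\mu'')+\log(3eCB)+\Big(\frac1{r-1}+2\delta\Big)(\lambda L+\log4).$$
The constants $C$ and $B$ were chosen before $L$. Dividing by $L$ and letting $L\to+\infty$, we get
$$\limsup_{n\to+\infty}h(\nu_n)\le h(\mu'')+\Big(\frac1{r-1}+2\delta\Big)\lambda.$$
As $r$ and $\delta$ are arbitrary, the proposition is proved.\qed

\section{Construction of infinitely many large homoclinic classes}\label{sec-example}

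\subsection{First step. A piecewise affine map}
Set $I=[-1,1]$. For $d\in\{0,\pm\frac14,\pm\frac12\}$, set
$$\psi_d(t)=d+\frac t{20},\qquad I_d=\psi_d(I).$$
These five intervals are disjoint. The elements of $\CD=\{-\frac14,\frac14\}$ are called digits. For a word $w=(d_1,\dots,d_m)\in\CD^m$ we write $\psi_w=\psi_{d_1}\circ\dots\circ\psi_{d_m}$. This affine map has slope $20^{-m}$, and $|\psi_w|\le\frac3{10}$ on $I$ if $m\ge1$.

Let $\sA,\sB,\sC$ be three disjoint copies of the plane. We define a map $T$ on the union $R$ of eight disjoint rectangles. In the table, $d$ runs over $\CD$ and $J=[2-\frac1{40},2+\frac1{40}]$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l}
\text{rectangle}&\text{map }T\\ \hline
R_{\sA,d}=I_d\times I\subset\sA&(\psi_d(u),y)\mapsto(u,\psi_d(y))\in\sA\\
R_{\sA\sB}=I_{1/2}\times I\subset\sA&(x,y)\mapsto(-x,y)\in\sB\\
R_{\sB,d}=I\times I_d\subset\sB&(x,\psi_d(y))\mapsto(\psi_d(x),y)\in\sB\\
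R_{\sB\sC}=I\times I_0\subset\sB&(x,y)\mapsto(1+\frac x{40},\,40y-x)\in\sC\\
R_{\sC}=[-2,2]\times I\subset\sC&(p,q)\mapsto(\frac p{20},\,20q)\in\sC\\
R_{\sC\sA}=[-\frac12,\frac12]\times J\subset\sC&(p,2+\frac x{40})\mapsto(x,\frac{x+p}{40})\in\sA
\end{array}
$$

The eight images are disjoint. Indeed, in $\sA$ they are the $I\times I_d$ and a subset of $I\times I_0$. In $\sB$ they are $I_{-1/2}\times I$ and the $I_d\times I$. In $\sC$, one lies in $\{p\ge\frac{39}{40}\}$ and the other in $\{|p|\le\frac1{10}\}$. The Jacobian determinant of $T$ is $-1$ on $R_{\sA\sB}$ and $R_{\sC\sA}$, and $+1$ elsewhere. We give $\sA$ the usual orientation, and $\sB$ and $\sC$ the opposite one. Then $T$ is injective and preserves orientation.

A \emph{full orbit} is a sequence $(\zeta_j)_{j\in\Z}$ in $R$ with $T(\zeta_j)=\zeta_{j+1}$. The full orbits which stay in $\sA$ form a linear horseshoe $\Lambda_\sA$, conjugate to the full shift on two symbols. Those which stay in $\sB$ form a second one, $\Lambda_\sB$. The only full orbit which stays in $\sC$ is the fixed point $0_\sC$. An orbit can change plane only in the cyclic order $\sA\to\sB\to\sC\to\sA$.

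\subsection{Second step. A conserved quantity}

\begin{definition}
A point of $R_{\sC\sA}$ has level $k\ge1$ and coordinates $(x,v)\in I^2$ if it is equal to
$$\Big(20^{-k}\big(1+\tfrac v{40}\big),\ 2+\tfrac x{40}\Big).$$
\end{definition}

A point has at most one level.

\begin{lemma}\label{lem-level}
Let $\zeta\in R_{\sC\sA}$ have a first return $\zeta'$ to $R_{\sC\sA}$. Then $\zeta'$ has a level. If $\zeta$ has level $k$, then $\zeta'=T^{3k+3}(\zeta)$ has level $k$ too, and their coordinates satisfy
\begin{equation}\label{eq-return}
x=\psi_w\big(\tfrac12+\tfrac u{20}\big),\qquad x'=v+4u,\qquad v'=\psi_w\big(-\tfrac12-\tfrac u{20}\big)
\end{equation}
for some $w\in\CD^k$ and $u\in I$. Conversely, if $x,v,x',v',u\in I$ and $w\in\CD^k$ satisfy \eqref{eq-return}, then the point of level $k$ with coordinates $(x,v)$ returns to the one with coordinates $(x',v')$.
\end{lemma}

\begin{proof}
Write $\zeta=(p,2+\frac x{40})$. Then $T(\zeta)=(x,y_0)\in\sA$, with $y_0=\frac{x+p}{40}\in I_0$. The orbit visits rectangles $R_{\sA,d_1},\dots,R_{\sA,d_m}$, with $m\ge0$, and then $R_{\sA\sB}$. Set $w=(d_1,\dots,d_m)$. The point reached in $R_{\sA\sB}$ is $(\hat x,y_m)$, where
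$$\hat x=\tfrac12+\tfrac u{20}\ \ (u\in I),\qquad x=\psi_w(\hat x),\qquad y_m=\psi_{d_m}\circ\dots\circ\psi_{d_1}(y_0).$$
It is sent to $(-\hat x,y_m)\in\sB$. The second coordinate now forces the orbit to visit $R_{\sB,d_m},\dots,R_{\sB,d_1}$, and to arrive at $(v',y_0)\in R_{\sB\sC}$ with $v'=\psi_w(-\hat x)$. The next point is $(1+\frac{v'}{40},q)\in\sC$, where
$$q=40y_0-v'=p+\psi_w(\hat x)-\psi_w(-\hat x)=p+20^{-m}\big(1+\tfrac u{10}\big).$$
This point is not in $R_{\sC\sA}$. So the orbit makes $k'\ge1$ steps in $R_\sC$ and arrives at
$$\zeta'=\Big(20^{-k'}\big(1+\tfrac{v'}{40}\big),\ 20^{k'}q\Big),\qquad\text{with }20^{k'}q\in J.$$
Thus $\zeta'$ has level $k'$.

Assume that $\zeta$ has level $k$, so that
$$q=20^{-k}\big(1+\tfrac v{40}\big)+20^{-m}\big(1+\tfrac u{10}\big).$$
If $m\ne k$, then $20^{\min(k,m)}q\in[0.9,1.2]$. Every number $20^jq$, $j\in\Z$, is then at most $1.2$ or at least $18$, and none belongs to $J$. Hence $m=k$, and
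$$20^kq=2+\tfrac{v+4u}{40}\in\big[2-\tfrac18,2+\tfrac18\big].$$
This forces $k'=k$ and gives $x'=v+4u$. The number of iterates is $1+k+1+k+1+k$.

Conversely, under \eqref{eq-return} all the steps above are defined. For the steps in $R_\sC$, note that $0<20^jq\le\frac3{20}$ for $j<k$.
\end{proof}

It follows that if a full orbit visits $R_{\sC\sA}$ infinitely often in the past and in the future, then all these visits have a level, and it is always the same. We denote by $\Lambda_k$ the union of those orbits whose level is $k$.

\begin{lemma}\label{lem-horseshoes}
\begin{enumerate}
\item Each $\Lambda_k$ is a compact hyperbolic set, and $T^{3k+3}$ on $\Lambda_k\cap R_{\sC\sA}$ is conjugate to the full shift on $2^k$ symbols.
\item The closure $S$ of $\Lambda_\sA\cup\Lambda_\sB\cup\{0_\sC\}\cup\bigcup_k\Lambda_k$ is contained in the interior of $R$.
\item A full orbit which is recurrent in both directions lies in $\Lambda_\sA$, $\Lambda_\sB$, $\{0_\sC\}$ or some $\Lambda_k$.
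\item If a full orbit tends to $\Lambda_k$ in the past and to $\Lambda_{k'}$ in the future, then $k=k'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(x_j,v_j)$ be the coordinates of the successive visits to $R_{\sC\sA}$ of an orbit in $\Lambda_k$, and let $w_j,u_j$ be given by \eqref{eq-return}. Eliminating $x_j$ and $v_j$ gives
\begin{equation}\label{eq-fixed}
u_j=\tfrac14\Big[\psi_{w_{j+1}}\big(\tfrac12+\tfrac{u_{j+1}}{20}\big)-\psi_{w_{j-1}}\big(-\tfrac12-\tfrac{u_{j-1}}{20}\big)\Big].
\end{equation}
For any sequence $(w_j)\in(\CD^k)^\Z$, the right hand side is a contraction of $I^\Z$ for the supremum norm, with values in $[-\frac3{20},\frac3{20}]^\Z$. So \eqref{eq-fixed} has exactly one solution, and each $u_j$ depends continuously on $(w_i)_i$. By the converse part of Lemma \ref{lem-level}, this solution defines an orbit in $\Lambda_k$. As $x_j$ determines $w_j$, we get the conjugacy. By \eqref{eq-return}, the derivative of the return map in the coordinates $(x,v)$ is the constant matrix
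$$\begin{pmatrix}4\cdot20^{k+1}&1\\-1&0\end{pmatrix},$$
which has determinant 1 and trace larger than 2. Hence $\Lambda_k$ is hyperbolic.

(2) On $\Lambda_k$ we have $|u_j|\le\frac3{20}$ and $|x_j|,|v_j|\le\frac3{10}$. Let us follow the orbit described in the proof of Lemma \ref{lem-level}. In $R_{\sC\sA}$ it satisfies $|p|\le\frac1{10}$ and $|q-2|\le\frac3{400}$. In $R_\sC$ it satisfies $|p|\le\frac{41}{40}$ and $|q|\le\frac3{20}$. In $\sA$ and $\sB$, both coordinates belong to the union of the five intervals $\psi_d([-\frac35,\frac35])$, and this also holds on $\Lambda_\sA$ and $\Lambda_\sB$. These conditions do not depend on $k$, and they define a compact subset of the interior of $R$.

(3) If the orbit does not stay in one plane, then by recurrence it goes around the cycle $\sA\to\sB\to\sC\to\sA$ infinitely often in the past and in the future. It thus lies in some $\Lambda_k$.

(4) The rectangles are compact and disjoint. Hence the orbit visits $R_{\sC\sA}$ once every $3k+3$ iterates in the far past, and once every $3k'+3$ iterates in the far future. All its visits have the same level, so $k=k'$ by Lemma \ref{lem-level}.
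\end{proof}

\subsection{Third step. From the map to a flow}
Let $M$ be any closed 3-manifold, let $D$ be the closed unit disc, and fix $\tau>0$.

\subsubsection{Extension to the disc}
Embed large squares of $\sA$, $\sB$ and $\sC$, containing $R\cup T(R)$, disjointly in the interior of $D$, respecting the orientations chosen above. The map $T$ extends to an orientation preserving embedding of eight disjoint smooth discs, slightly larger than the rectangles. By the disc theorem \cite[Chapter 8, Section 3]{Hirsch}, it extends to a $C^\infty$ diffeomorphism $F$ of $D$, which is isotopic to the identity through an isotopy with compact support in the interior of $D$. Let $D'$ be a smaller concentric closed disc whose interior contains $R$ and this support.

\subsubsection{Suspension}
Since $M$ has zero Euler characteristic, it carries a $C^\infty$ vector field $Y$ without singularity. Take a solid torus $D\times\R/\Z$ embedded in a coordinate ball. Any two maps from a solid torus to $\R^3\setminus\{0\}$ are homotopic. We may therefore modify $Y$, without creating singularities, so that near this solid torus it is the unit vector field along the factor $\R/\Z$. Then choose $s>0$ such that
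$$\frac{\log2}s>\htop(Y).$$
Let $\varrho:D\to(0,+\infty)$ be a $C^\infty$ function equal to $1$ near $\partial D$, to $s\tau$ on $R_\sC$, and to $s$ on the seven other rectangles. The suspension of $F$ with roof function $\varrho$ is the vector field $\partial_z$ on
$$\{(\zeta,z):\zeta\in D,\ 0\le z\le\varrho(\zeta)\}\big/(\zeta,\varrho(\zeta))\sim(F(\zeta),0).$$
Thanks to the isotopy, this manifold is diffeomorphic to $D\times\R/\Z$ by a diffeomorphism which is the identity near the boundary. We replace $Y$ by this suspension in the solid torus.

\subsubsection{Plugs}
The compact set $Z=D'\setminus\operatorname{int}R$ is disjoint from $S$, by Lemma \ref{lem-horseshoes}. Cover it by finitely many closed round annuli $N_i$, each contained in the interior of a concentric closed annulus $N_i^+\subset\operatorname{int}D\setminus S$. Choose disjoint closed intervals $J_i\subset(0,\min\varrho)$. In each box $N_i^+\times J_i$ we insert a Wilson plug \cite{Wil}, as follows.

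Use polar coordinates $(\mathrm r,\phi)$ on $N_i^+$, and let $z_i^-<z_i^+$ be interior points of $J_i$, symmetric about its midpoint. Replace $\partial_z$ by
$$\alpha(\mathrm r,z)\,\partial_z+\omega(\mathrm r,z)\,\partial_\phi,$$
where the $C^\infty$ functions $\alpha$ and $\omega$ satisfy:
\begin{itemize}
\item $(\alpha,\omega)=(1,0)$ near the boundary of the box,
\item $\alpha$ is even and $\omega$ is odd with respect to the midpoint of $J_i$,
\item $\alpha\ge0$ vanishes exactly on $N_i\times\{z_i^-,z_i^+\}$, and $\omega\ne0$ there.
\end{itemize}
Along orbits in the box, $\mathrm r$ is constant and $z$ is non-decreasing. An orbit which enters above $N_i$ never leaves. An orbit which enters elsewhere leaves with the same $(\mathrm r,\phi)$, because $\int_{J_i}(\omega/\alpha)\,dz=0$. An orbit which stays in the box for all positive times, or for all negative times, tends in that direction to a periodic orbit in $N_i\times\{z_i^\pm\}$.

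Let $X$ be the resulting vector field on $M$. It is $C^\infty$ and has no singularity. The solid torus is invariant, and $X=Y$ outside it. Moreover:
\begin{enumerate}
\item[(X1)] When a point $\zeta$ of the section $D\times\{0\}$ returns to it, its first return is $F(\zeta)$. The points of $Z$ do not return.
\item[(X2)] Above a neighborhood of $S$, the suspension has not been changed.
\item[(X3)] An orbit in the solid torus which meets the section only finitely often in the future (resp.\ in the past) tends to a periodic orbit in a plug in the future (resp.\ in the past).
\end{enumerate}
By (X2), the sets $\Lambda_\sA$, $\Lambda_\sB$ and $\Lambda_k$ give suspended horseshoes $\widehat\Lambda_\sA$, $\widehat\Lambda_\sB$ and $\widehat\Lambda_k$ for $X$.

\begin{lemma}\label{lem-trace}
Suppose that an orbit of $X$ meets the section $D\times\{0\}$ infinitely often in the past and in the future. Then either it is periodic, or its intersections with the section form a full orbit of $T$.
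\end{lemma}

\begin{proof}
By (X1), the intersections form an orbit of $F$ which avoids $Z$. If one of them is outside $D'$, it is fixed by $F$. Otherwise they all lie in $D'\setminus Z\subset R$, where $F=T$.
\end{proof}

\section{End of the proofs of the theorems}\label{sec-end}

\subsection{Proof of Theorem \ref{th-B}}
Passing to a subsequence, we may assume that $h(\nu_n)$ converges to the $\limsup$, which we denote by $h_\infty$. Let $\CH_1,\CH_2,\dots$ be the homoclinic classes (Lemma \ref{lem-order}). Grouping the ergodic components of $\mu$ gives a sum of mutually singular invariant measures
$$\mu=\mu_0+\sum_{i\ge1}\mu_i,$$
where the components of $\mu_i$ are in $\CH_i$ for $i\ge1$, and those of $\mu_0$ are not hyperbolic. Then $h(\mu_0)=0$ and $h(\mu)=\sum_{i\ge1}h(\mu_i)<+\infty$.

Fix $i\ge1$. If $\eta\preceq\nu_n\preceq\eta'$ with $\eta,\eta'\in\CH_i$, then $\nu_n\in\CH_i$ by transitivity, and this happens for at most one $n$. For every other $n$, at least one of the following holds:
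\begin{itemize}
\item[(u)] $\nu_n\not\preceq\eta$ for all $\eta\in\CH_i$,
\item[(s)] $\eta\not\preceq\nu_n$ for all $\eta\in\CH_i$.
\end{itemize}
Fix $p\ge1$. Along a further subsequence, we can split $\{1,\dots,p\}$ into two sets $I_u$ and $I_s$, such that for all $n$, (u) holds when $i\in I_u$ and (s) holds when $i\in I_s$. Apply Proposition \ref{prop-loss} to $X$ with $\mu'=\sum_{i\in I_u}\mu_i$, and to $-X$ with $\mu'=\sum_{i\in I_s}\mu_i$. We get
$$h_\infty\le h(\mu)-\sum_{i\in I_u}h(\mu_i)\qquad\text{and}\qquad h_\infty\le h(\mu)-\sum_{i\in I_s}h(\mu_i).$$
Adding these inequalities gives $2h_\infty\le2h(\mu)-\sum_{i=1}^ph(\mu_i)$. Letting $p\to+\infty$ gives $2h_\infty\le h(\mu)$.\qed

\subsection{Proof of Theorem \ref{th-A}}
Let $\mathcal V$ be a set of continuous potentials which is compact for the uniform norm, and let $a>0$. We claim that the ergodic equilibrium states with entropy at least $a$ of all the potentials in $\mathcal V$ belong to finitely many homoclinic classes.

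Otherwise there are such equilibrium states $\nu_n$, for potentials $V_n\in\mathcal V$, in pairwise distinct classes. We may assume that $V_n\to V_\infty$ and $\nu_n\to\mu$. The pressure is continuous for the uniform norm, so
$$h(\nu_n)=\CP(V_n)-\int V_n\,d\nu_n\longrightarrow h_\infty:=\CP(V_\infty)-\int V_\infty\,d\mu\ \ge\ h(\mu).$$
By Theorem \ref{th-B}, $h_\infty\le\frac12h(\mu)\le\frac12h_\infty$. This contradicts $a\le h_\infty<+\infty$, and the claim is proved. With Theorem \ref{th-locuniq} and $\mathcal V=\{V\}$, it gives the first assertion of Theorem \ref{th-A}.

For the two other assertions, consider
$$\Phi(\beta)=\CP(\beta V)-\beta\,m(V)=\sup_\mu\Big\{h(\mu)-\beta\Big(m(V)-\int V\,d\mu\Big)\Big\}.$$
This function is continuous, non-negative and non-increasing on $[0,+\infty)$. It is positive on $[0,\beta_c)$ and vanishes on $[\beta_c,+\infty)$. The equilibrium states for $\beta V$ are the measures which realize this supremum.

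If $\beta\le\beta_0<\beta_c$, they have entropy at least $\Phi(\beta_0)>0$. Item (1) follows from Theorem \ref{th-locuniq} and from the claim for $\mathcal V=\{\beta V:0\le\beta\le\beta_0\}$.

If $\beta>\beta_c$ and $\mu$ is an equilibrium state for $\beta V$, set $\Delta=m(V)-\int V\,d\mu\ge0$. Then $h(\mu)=\beta\Delta$ because $\Phi(\beta)=0$, and $h(\mu)\le\beta_c\Delta$ because $\Phi(\beta_c)=0$. Hence $\Delta=0$ and $h(\mu)=0$, which is item (2).\qed

\subsection{Proof of Theorem \ref{th-C}}
Item (2) is immediate from Theorem \ref{th-B}, since $h(\mu)\le\htop(X)$.

Suppose that (1) fails. By the variational principle, there are ergodic measures $\nu_n$ with $h(\nu_n)>a$, supported in pairwise distinct chain recurrence classes. We may assume that $\nu_n\to\mu$ and that the sets $\supp\nu_n$ converge in the Hausdorff topology. These sets are transitive, so their limit is chain transitive. It is thus contained in one chain recurrence class $\mathcal C$, and it contains $\supp\mu$.

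Let $\mu'$ be the part of $\mu$ formed by its hyperbolic ergodic components. The remaining part has zero entropy. Suppose that for infinitely many $n$ we had $\nu_n\not\preceq\eta$ for all hyperbolic $\eta$ supported in $\mathcal C$. Then Proposition \ref{prop-loss} would give $h(\nu_n)\to0$ along these $n$, which is false. So for every large $n$ there is $\eta$ supported in $\mathcal C$ with $\nu_n\preceq\eta$. In particular some orbit tends to $\supp\nu_n$ in the past and to $\mathcal C$ in the future. The same argument for $-X$ gives an orbit going from $\mathcal C$ to $\supp\nu_n$. Hence $\supp\nu_n\subset\mathcal C$ for all large $n$, a contradiction.\qed

\subsection{Proof of Theorem \ref{th-D}}
Let $X$ be the vector field of Section \ref{sec-example}, with $\tau=\eps$.

$\bullet$ \emph{Entropy of the horseshoes.} The roof function is equal to $s$ on $\Lambda_\sA$ and $\Lambda_\sB$, so $\widehat\Lambda_\sA$ and $\widehat\Lambda_\sB$ have entropy $(\log2)/s$. Between two visits to $R_{\sC\sA}$, an orbit of $\Lambda_k$ makes $k$ steps in $R_\sC$ and $2k+3$ steps in the other rectangles. So $\widehat\Lambda_k$ is the suspension of the full shift on $2^k$ symbols with constant roof $s((2+\tau)k+3)$, and
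\begin{equation}\label{eq-hk}
\htop(X|\widehat\Lambda_k)=\frac k{(2+\tau)k+3}\cdot\frac{\log2}s.
\end{equation}

$\bullet$ \emph{Entropy of $X$.} Let $\nu$ be ergodic with positive entropy. If it is carried by the complement of the solid torus, then $h(\nu)\le\htop(Y)<(\log2)/s$. Otherwise, $\nu$-almost every orbit lies in the solid torus, is recurrent in both directions and is not periodic. By (X3) it meets the section infinitely often in the past and in the future. By Lemma \ref{lem-trace} and Lemma \ref{lem-horseshoes}(3), $\nu$ is carried by $\widehat\Lambda_\sA$, $\widehat\Lambda_\sB$ or some $\widehat\Lambda_k$. Hence
$$\htop(X)=\frac{\log2}s.$$
By \eqref{eq-hk}, $\htop(X|\widehat\Lambda_k)/\htop(X)$ tends to $1/(2+\eps)>\frac12-\eps$. Item (1) thus holds once finitely many $k$ are discarded.

$\bullet$ \emph{Absence of connections.} Consider an orbit in $W^u(\widehat\Lambda_k)\cap W^s(\widehat\Lambda_{k'})$. It meets the section infinitely often in the past and in the future. If it is periodic, it lies in both horseshoes and $k=k'$. If not, Lemma \ref{lem-trace} gives a full orbit of $T$, which tends to $\Lambda_k$ in the past and to $\Lambda_{k'}$ in the future. Then $k=k'$ by Lemma \ref{lem-horseshoes}(4). This is item (2).

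The measures of maximal entropy of the $\widehat\Lambda_k$ therefore belong to pairwise distinct homoclinic classes. Any of their accumulation points has entropy at most $\htop(X)$. This shows that $\frac12$ cannot be lowered in Theorem \ref{th-B} or in Theorem \ref{th-C}(2).\qed

\begin{remark}
For the disc diffeomorphism $F$, the theorem of \cite{BCS1} shows that the $\Lambda_k$ fall into finitely many homoclinic classes. By Lemma \ref{lem-horseshoes}(4), every orbit of $F$ which connects two of them leaves $R$, and these are orbits that the plugs trap. For $X$, Theorem \ref{th-C}(1) shows that pseudo-orbits still connect them: the $\widehat\Lambda_k$ lie in finitely many chain recurrence classes.
\hfill$\blacksquare$
\end{remark}

\end{document}
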